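# A Weil representation for the Jacquet–Langlands correspondence in every degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** We realize the local Jacquet–Langlands correspondence by an explicit integral operator. Let $B$ be a central simple algebra of degree $n$ over a non-Archimedean local field $F$. We write down a unitary representation of $\mathrm{GL}_n(F)\times B^\times\times B^\times$ whose spectrum is the graph of the correspondence. Its kernel involves only an additive character and the reduced characteristic polynomial. There is no restriction on $n$, on $B$, on the characteristic of $F$, or on ramification. In particular, we obtain the Kirillov model of every discrete series representation of $\mathrm{GL}_n(F)$ from a finite-dimensional representation of a division algebra. For $n=2$ we recover the Weil representation used by Jacquet and Langlands.

## 1. Introduction

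### 1.1. Motivation

Let $D$ be a central division algebra of degree $n$ over $F$. The Jacquet–Langlands correspondence attaches to each irreducible smooth representation $\rho$ of $D^\times$ an essentially square-integrable representation $\mathrm{JL}(\rho)$ of $\mathrm{GL}_n(F)$. For $n=2$, Jacquet and Langlands [JL, §4] constructed it inside the Weil representation of the quadratic space $D$. There the Borel subgroup acts by elementary formulas, and the Weyl element acts by the Fourier transform of $D$.

For $n>2$ the reduced norm is not quadratic, and this construction is unavailable. The correspondence was established through the trace formula [Ro, DKV], and in positive characteristic in [Ba1]. These results characterize $\mathrm{JL}(\rho)$ by a character identity, but they do not produce its operators. By Gelfand and Kazhdan [GK], only one operator is missing: in the Kirillov model, a maximal parabolic subgroup acts by formulas that depend only on the central character. The problem is to express the action of one further element in terms of $\rho$.

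Other descriptions of the correspondence are known. It occurs in the cohomology of the Lubin–Tate tower [HT, Mi], and it has been described through types for large classes of representations [BH, SS]. Weinstein [We] gave a second Fourier-analytic construction for $n=2$. Chai [Ch] proved a kernel formula for the Kirillov model, but its kernel is the Bessel function of the representation itself. Kazhdan [Ka] proposed algebraic constructions for the related problem in which $D$ is replaced by a field. To our knowledge, no formula for the missing operator in terms of $\rho$ was known for general $n$.

We give such a formula for all $n$ and all inner forms. Our proof uses the known character identity, so it is not a new proof of the existence of the correspondence.

### 1.2. Main results: division algebras

Let $F$ have arbitrary characteristic and residue cardinality $q$. Fix $n\geq2$ and a non-trivial additive character $\psi$. Put $G=\mathrm{GL}_n(F)$, with center $Z$. Let $e_1,\dots,e_n$ be the standard row vectors, and put $e=e_n$. The mirabolic subgroup is
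$$P=\{p\in G: ep=e\}.$$
It contains the upper unitriangular group $N$, on which we set $\psi(u)=\psi(\sum_i u_{i,i+1})$.

Give $F$ its self-dual measure, and write $d^+$ for Lebesgue measure in the free entries of a matrix. Then $d_rp=|\det p|^{1-n}d^+p$ is a right Haar measure on $P$. Let $dy$ be its quotient by $d^+u$ on $N\backslash P$. For a central simple algebra $B$ of degree $n$, give $B^\times$ the measure $d\gamma=|\mathrm{Nrd}\,\gamma|^{-n}d^+\gamma$, where $d^+\gamma$ is self-dual for $\psi(\mathrm{Trd}(\gamma\gamma'))$. This includes $B^\times=G$.

Let $\mathcal S$ be the space of smooth functions $\phi$ on $P$, compactly supported modulo $N$, with $\phi(uy)=\psi(u)\phi(y)$. Define
$$\tau(p)\phi(y)=\phi(yp),\qquad \nu\phi(y)=|\det y|\,\phi(y),\qquad \langle\phi,\phi'\rangle=\int_{N\backslash P}\phi(y)\overline{\phi'(y)}\,dy.$$
We always realize a generic irreducible representation $\pi$ of $G$ in its Kirillov model. This is a space of functions on $P$ that contains $\mathcal S$, and $P$ acts on it by $\tau$. The numbers $\langle\pi(g)\phi,\phi'\rangle$, for $\phi,\phi'\in\mathcal S$, determine the functions $\pi(g)\phi$, and these functions span the model.

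Let $\mathcal A=F^{n-1}\times F^\times$. We identify $a\in\mathcal A$ with the polynomial $T^n-a_1T^{n-1}-\dots-a_n$, whose companion matrix is
$$C(a)=\begin{pmatrix}a_1&\cdots&a_{n-1}&a_n\\1&&&0\\&\ddots&&\vdots\\&&1&0\end{pmatrix}.$$
Write $a(\gamma)$ for the reduced characteristic polynomial of $\gamma\in B^\times$.

For $g\in G\smallsetminus ZP$, let $X_g$ be the set of invertible matrices whose last two rows are $eg$ and $e$, in this order. If $x\in X_g$, then $gx^{-1}C(a)^{-1}x\in P$, because $egx^{-1}=e_{n-1}=eC(a)$.

**Definition 1.1.** For $g\notin ZP$ and $\phi,\phi'\in\mathcal S$, put
$$K_{g,\phi,\phi'}(a)=|\det g|\int_{X_g}\big\langle\tau\big(gx^{-1}C(a)^{-1}x\big)\nu\phi,\ \nu\phi'\big\rangle\,\frac{d^+x}{|\det x|^n}.\tag{1.1}$$
We abbreviate $K_{g,\phi,\phi'}(a(\gamma))$ to $K_{g,\phi,\phi'}(\gamma)$.

No representation of $G$ or of $B^\times$ enters this definition. The integrand has compact support when $a$ is separable and irreducible (Lemma 3.2). This covers almost every element of $D^\times$.

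**Theorem 1.2.** *Let $g\notin ZP$ and $\phi,\phi'\in\mathcal S$. The function $K_{g,\phi,\phi'}$ agrees almost everywhere on $D^\times$ with an element of $C_c^\infty(D^\times)$. For every irreducible smooth representation $\rho$ of $D^\times$, the representation $\pi=\mathrm{JL}(\rho)$ satisfies*
$$\langle\pi(g)\phi,\phi'\rangle=\frac{(-1)^{n-1}}{\dim\rho}\int_{D^\times}K_{g,\phi,\phi'}(\gamma)\,\mathrm{tr}\,\rho(\gamma)\,d\gamma.$$

The character identity prescribes the character of $\pi$ only on elliptic elements. Theorem 1.2 gives it on all of $G$. Fix, for the rest of the article, a unit vector $\phi_0\in\mathcal S$ supported where $|\det y|=1$.

**Corollary 1.3.** *If $\rho$ is unitary and $f\in C_c^\infty(G)$, then, as an iterated integral,*
$$\mathrm{tr}\,\pi(f)=\frac{(-1)^{n-1}}{\dim\rho}\int_P\int_G\int_{D^\times}f(x^{-1}gx)\,K_{g,\phi_0,\phi_0}(\gamma)\,\mathrm{tr}\,\rho(\gamma)\,d\gamma\,dg\,d_rx.$$

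### 1.3. Main results: all inner forms

Now let $B$ be the algebra of $m\times m$ matrices over a central division algebra of degree $n/m$. Put $G'=B^\times$ and $\epsilon=(-1)^{n-m}$.

Let $\mathcal A^{\mathrm{rs}}\subset\mathcal A$ be the set of separable polynomials. At reducible polynomials we read (1.1) as a principal value. Let $K_j$ be the contribution of the set $|\det x|=q^{-j}$. We will prove that $\sum_jK_j$ converges, as a distribution on $\mathcal A^{\mathrm{rs}}$, to a locally constant function. We denote this function by $K_{g,\phi,\phi'}$.

Let $\rho$ be an irreducible smooth representation of $G'$ with cuspidal support $(\sigma_1,\dots,\sigma_r)$. The normalized induction
$$I(\rho)=\mathrm{JL}(\sigma_1)\times\dots\times\mathrm{JL}(\sigma_r)$$
has exactly one generic constituent, which we call $\pi_\rho$. For tempered $\rho$, it is the usual transfer $\mathrm{JL}(\rho)$.

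**Theorem 1.4.** *The function $\epsilon K_{g,\phi,\phi'}$ is locally integrable on $G'$ and belongs to the Bernstein center of $G'$. It acts on every irreducible smooth $\rho$ by the scalar $\langle\pi_\rho(g)\phi,\phi'\rangle$.*

Let $\mathcal H$ be the Hilbert completion of $\mathcal S$, and let $R$ be right translation on $L^2(G')$.

**Theorem 1.5.** *There is a unique unitary representation $\omega$ of $G$ on $\mathcal H\mathbin{\widehat\otimes}L^2(G')$ such that $\omega(zp)=\tau(p)\otimes R(z)$ for $z\in Z$ and $p\in P$, and*
$$\langle\omega(g)(\phi\otimes f),\phi'\otimes f'\rangle=\epsilon\int_{G'}K_{g,\phi,\phi'}(\gamma)\,\langle R(\gamma)f,f'\rangle\,d\gamma\tag{1.2}$$
*for $g\notin ZP$, $\phi,\phi'\in\mathcal S$ and $f,f'\in C_c^\infty(G')$. It commutes with right and left translations by $G'$. As a representation of $G\times G'\times G'$,*
$$\omega\cong\int^\oplus\mathrm{JL}(\rho)\otimes\rho\otimes\rho^\vee\,d\mu'(\rho),$$
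*where $\mu'$ is the Plancherel measure of $G'$.*

### 1.4. Outline

The main step is to average over $P$ by conjugation. On the geometric side, $P$ acts simply transitively on the matrices that have a given characteristic polynomial and have $e$ as a cyclic vector. On the spectral side, $\tau$ is a square-integrable representation of $P$, so averaging an operator produces its trace.

Unfolding conjugation integrals to the mirabolic subgroup goes back to Jacquet and Zagier [JZ]. Sakellaridis [Sa] uses this Rankin–Selberg method to compare trace formulas in rank one. Beuzart-Plessis [BP] combines the Kirillov inner product with the Plancherel formula, as we do.

In §2 we prove the orthogonality relations and write each matrix coefficient as the trace of a test function. In §3 we introduce companion coordinates. In §4 we compute the spectral expansion of the kernel, and in §5 we prove the main theorems. In §6 we work out the case $n=2$.

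## 2. The mirabolic representation

The measure $d_lp=|\det p|^{-1}d_rp$ is a left Haar measure on $P$, and inversion exchanges $d_lp$ and $d_rp$. We will often use
$$d_r(p_0p)=|\det p_0|\,d_rp,\qquad \tau(p)\nu=|\det p|\,\nu\tau(p).\tag{2.1}$$

### 2.1. Kirillov models

We recall the following results [GK, BZ, Be1].

- The $P$-module $\mathcal S$ is irreducible, and its $(N,\psi)$-coinvariants are non-zero.
- For generic irreducible $\pi$, restriction of Whittaker functions to $P$ is injective. The image, which is the Kirillov model, contains $\mathcal S$. It equals $\mathcal S$ if $\pi$ is supercuspidal.
- A tempered irreducible $\pi$ is generic. Its Kirillov model lies in $\mathcal H$, and the inner product is $G$-invariant.

Thus all tempered irreducible representations act on the same Hilbert space $\mathcal H$, and each extends $\tau$.

**Lemma 2.1.** *For $\alpha,\beta\in\mathcal S$, the function $p\mapsto\langle\tau(p)\alpha,\beta\rangle$ belongs to $C_c^\infty(P)$.*

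*Proof.* Choose a unitary supercuspidal representation of $G$. The function is the restriction of one of its matrix coefficients, and these have compact support modulo $Z$. The map $P\to G/Z$ is a closed embedding. ∎

### 2.2. Orthogonality relations

The next lemma is an instance of the relations of Duflo and Moore [DM]. We prove it because the constant matters.

**Lemma 2.2.** *For $u,u'\in\mathcal H$ and $v,v'\in\mathcal S$,*
$$\int_P\langle\tau(p)u,v\rangle\,\overline{\langle\tau(p)u',v'\rangle}\,d_rp=\langle u,u'\rangle\,\langle\nu^{-1}v',v\rangle.$$
*Both factors in the integrand are square-integrable.*

*Proof.* By polarization and density, it suffices to prove, for $u,v\in\mathcal S$, that
$$\int_P|\langle\tau(p)u,v\rangle|^2\,d_rp=\|u\|^2\,\|\nu^{-1/2}v\|^2.\tag{2.2}$$
Write $p=\begin{pmatrix}t&b\\0&1\end{pmatrix}$ with $t\in\mathrm{GL}_{n-1}(F)$. Then $d_rp=db\,dt$, where $dt=|\det t|^{1-n}d^+t$. We view $u$ and $v$ as functions on $\mathrm{GL}_{n-1}(F)$.

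For $n=2$ the matrix coefficient is $\int_{F^\times}\psi(yb)u(yt)\overline{v(y)}\,dy$. The Plancherel formula in $b$, followed by integration in $t$, gives (2.2).

Let $n\geq3$, and use primes for the objects attached to $n-1$. For $0\neq\xi\in F^{n-1}$, choose $s(\xi)\in\mathrm{SL}_{n-1}(F)$ with last row $\xi$, measurably in $\xi$. In the coordinates $t=p's(\xi)$ we have $dt=d_lp'\,d\xi$. Put $u_\xi(p')=u(p's(\xi))$, and define $v_\xi$ in the same way. Then
$$\|u\|^2=\int\|\nu^{-1/2}u_\xi\|^2\,d\xi,\qquad \|\nu^{-1/2}v\|^2=\int\|\nu^{-1}v_\xi\|^2\,d\xi,$$
$$\langle\tau(p)u,v\rangle=\int\psi(\xi b)\int_{N'\backslash P'}u(y's(\xi)t)\,\overline{\nu^{-1}v_\xi(y')}\,dy'\,d\xi.$$
Apply the Plancherel formula in $b$, and substitute $s(\xi)t=p's(\xi')$. The left side of (2.2) becomes
$$\iint\int_{P'}\big|\langle\tau'(p')u_{\xi'},\nu^{-1}v_\xi\rangle\big|^2\,d_lp'\,d\xi\,d\xi'.$$
After inverting $p'$, the induction hypothesis evaluates the inner integral as $\|\nu^{-1}v_\xi\|^2\|\nu^{-1/2}u_{\xi'}\|^2$. This proves (2.2). ∎

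For $\alpha,\beta\in\mathcal S$, put
$$m_{\alpha,\beta}(p)=\langle\tau(p)^{-1}\nu\alpha,\beta\rangle.$$
By Lemma 2.1, this function lies in $C_c^\infty(P)$.

**Corollary 2.3.**

1. *If $W$ lies in $\mathcal H$ or in a Kirillov model, then*
$$\int_Pm_{\alpha,\beta}(p)\,\tau(p)W\,d_rp=\langle W,\beta\rangle\,\alpha.$$
2. *If $A$ is an operator of finite rank on $\mathcal H$, then*
$$\int_P\langle\tau(x)A\tau(x)^{-1}\phi_0,\phi_0\rangle\,d_rx=\mathrm{tr}\,A.$$
*The integral of the absolute value is at most the trace norm $\|A\|_1$.*

*Proof.* For $W\in\mathcal H$, pair both sides of (1) with $v\in\mathcal S$ and use Lemma 2.2. At a given point of $P$, both sides depend only on the restriction of $W$ to a set that is compact modulo $N$. Cutting off $W$ therefore gives the other case.

For $A=\langle\,\cdot\,,u'\rangle u$, the integrand in (2) is $\langle\tau(x)u,\phi_0\rangle\overline{\langle\tau(x)u',\phi_0\rangle}$. Since $\nu\phi_0=\phi_0$, Lemma 2.2 and the Cauchy–Schwarz inequality give both claims. The general case follows from the singular value decomposition. ∎

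### 2.3. Matrix coefficients as traces

From now on, fix $g\notin ZP$ and $\phi,\phi'\in\mathcal S$. Write
$$K=K_{g,\phi,\phi'},\qquad c(\pi)=\langle\pi(g)\phi,\phi'\rangle,\qquad m_1=m_{\phi_0,\phi'},\qquad m_2=m_{\phi,\phi_0}.$$

The fibers of $h\mapsto eh$ are the cosets $Ph$. The map $p\mapsto egp$ is a submersion from $P$ to $F^n$, because $eg\notin Fe$. Hence $(p_1,p_2)\mapsto p_1gp_2$ is a submersion from $P\times P$ to $G$. There is therefore a function $\Phi\in C_c^\infty(G)$ such that, for all continuous $f$,
$$\int_G\Phi(h)f(h)\,dh=\iint m_1(p_1)m_2(p_2)f(p_1gp_2)\,d_rp_1\,d_rp_2.\tag{2.3}$$

**Proposition 2.4.** *Let $\pi$ be an irreducible smooth representation of $G$. If $\pi$ is generic, then*
$$\pi(\Phi)W=c(\pi)\langle W,\phi_0\rangle\phi_0,$$
*and so $\mathrm{tr}\,\pi(\Phi)=c(\pi)$. Otherwise $\pi(\Phi)=0$.*

*Proof.* We have $\pi(\Phi)=T_1\pi(g)T_2$, where $T_i=\int m_i(p)\pi(p)\,d_rp$. In the generic case, Corollary 2.3 gives $T_2W=\langle W,\phi_0\rangle\phi$ and $T_1W=\langle W,\phi'\rangle\phi_0$. The formula follows.

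In the other case, fix a vector $v$ of $\pi$. By (2.1), the map
$$\alpha\longmapsto\int_Pm_{\alpha,\phi_0}(p)\pi(p)v\,d_rp=\int_P\langle\tau(p)^{-1}\alpha,\phi_0\rangle\,\pi(p)v\,d_lp$$
is a $P$-homomorphism $\mathcal S\to\pi$. If it were non-zero, it would be injective. Exactness of $(N,\psi)$-coinvariants would then make $\pi$ generic. Thus $T_2=0$. ∎

## 3. Companion coordinates

For $h\in G$, let $\mathbf x(h)$ be the matrix with rows $eh^{n-1},\dots,eh,e$. Put
$$\delta(h)=\det\mathbf x(h),\qquad G^{\mathrm{cyc}}=\{h\in G:\delta(h)\neq0\}.$$
For $p\in P$ we have
$$\mathbf x(p^{-1}hp)=\mathbf x(h)p,\qquad\delta(p^{-1}hp)=\delta(h)\det p.\tag{3.1}$$
Give $\mathcal A$ the measure $d^*a=|a_n|^{-n}d^+a$. The following coordinates are classical; see [CN] for another use of them.

**Lemma 3.1.** *The map $(x,a)\mapsto h=x^{-1}C(a)x$ is an isomorphism $P\times\mathcal A\to G^{\mathrm{cyc}}$, and $dh=d_rx\,d^*a$. It carries $X_g\times\mathcal A$ onto $Pg\cap G^{\mathrm{cyc}}$. Writing $h=pg$ on this slice, we have*
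$$\frac{d_rp}{|\delta(pg)|}=|a_n|\,\frac{d^+x}{|\det x|^n}\,d^*a.\tag{3.2}$$

*Proof.* The Cayley–Hamilton theorem gives $\mathbf x(h)h=C(a(h))\mathbf x(h)$. Also $\mathbf x(C(a))=1$. Hence the inverse map is $h\mapsto(\mathbf x(h),a(h))$.

The same formulas define an isomorphism over $\mathbb Z$ from $P\times\mathbb A^n$ to the open subscheme $\delta\neq0$ of the space of all matrices. Consider its Jacobian with respect to the volume forms defining $d_rx\,d^+a$ and $d^+h$. It is a unit. It does not depend on $x$, because conjugation preserves the form defining $d^+h$. It therefore lies in $\mathbb Z[a_1,\dots,a_n]^\times=\{\pm1\}$. Thus
$$d^+h=|\det x|^{1-n}\,d^+x\,d^+a.$$
Since $|\det h|=|a_n|$, this gives $dh=d_rx\,d^*a$.

We have $eh=e_{n-1}x$. This identifies the slice. It also shows that the displayed equality holds on the slice when this common row is omitted from $d^+h$ and from $d^+x$. On the slice $d^+h=|\det g|^{n-1}d^+p$, so $d_rp=|a_n|^{1-n}d^+h$. Dividing by $|\delta(h)|=|\det x|$ gives (3.2). ∎

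**Lemma 3.2.** *Each $K_j$ belongs to $C_c^\infty(\mathcal A)$. Near a separable irreducible polynomial, the integrand of (1.1) is supported in a fixed compact subset of $X_g$. In particular, $\sum_jK_j$ is locally finite there.*

*Proof.* By Lemma 2.1, the integrand vanishes unless $h=x^{-1}C(a)x$ lies in a fixed compact set $\Omega\subset Pg$. The subset of $\Omega$ where $|\delta|=q^{-j}$ is compact and lies in $G^{\mathrm{cyc}}$. By Lemma 3.1, this proves the first claim.

A separable irreducible polynomial has a compact neighborhood $U$ consisting of such polynomials. If $a(h)\in U$, every non-zero vector is cyclic for $h$. Hence $\{h\in\Omega:a(h)\in U\}$ is also a compact subset of $G^{\mathrm{cyc}}$. ∎

## 4. The spectral expansion of the kernel

### 4.1. The Plancherel formula

Let $\mathrm{Temp}(G)$ be the tempered dual, let $\mu$ be the Plancherel measure, and put $f^\vee(h)=f(h^{-1})$. For $f\in C_c^\infty(G)$, the Plancherel formula [Wa] states that
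$$f(h)=\int_{\mathrm{Temp}(G)}\mathrm{tr}\big(\pi(h)\pi(f^\vee)\big)\,d\mu(\pi).\tag{4.1}$$
Each connected component of $\mathrm{Temp}(G)$ has finite measure. The function $\pi\mapsto\|\pi(f^\vee)\|_1$ is bounded and vanishes outside finitely many components.

The character $\Theta_\pi$ is locally integrable, and it is locally constant on the regular semisimple set. For positive characteristic, see [Le, Ba2]. The members of one component are induced from the unitary unramified twists of one discrete series representation of a Levi subgroup. By the formula for induced characters [vD], their characters are bounded by a single locally integrable function, and are locally constant uniformly in $\pi$. All these statements also hold for $G'$.

### 4.2. Computation of the kernel

By Proposition 2.4, $c(\pi)=\mathrm{tr}\,\pi(\Phi)$ is a bounded continuous function on $\mathrm{Temp}(G)$, supported on finitely many components. The following proposition is the core of the article.

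**Proposition 4.1.** *The series $\sum_jK_j$ converges, as a distribution on $\mathcal A^{\mathrm{rs}}$, to the locally constant function*
$$K(a)=\int_{\mathrm{Temp}(G)}c(\pi)\,\Theta_\pi\big(C(a)^{-1}\big)\,d\mu(\pi).$$

*Proof.* By linearity, we may assume that $\phi$ is supported where $|\det y|=q^{-i}$. Then $\nu\phi=q^{-i}\phi$, and $|\det p_2|=q^i$ on the support of $m_2$.

Take $\theta\in C_c^\infty(\mathcal A^{\mathrm{rs}})$ and a compact open subgroup $P_0\subset P$. Using Lemma 3.1, define $f\in C_c^\infty(G^{\mathrm{cyc}})$ by
$$f\big(y^{-1}C(a)y\big)=\theta(a)\,\frac{\mathbf 1_{P_0}(y)}{\mathrm{vol}(P_0)}.$$
We compute the integral over $P$ of
$$J(x)=\int_G\Phi(h)f(x^{-1}hx)\,dh$$
in two ways.

**Step 1: the spectral side.** By (4.1) and Proposition 2.4,
$$J(x)=\int c(\pi)\,\big\langle\tau(x)\pi(f^\vee)\tau(x)^{-1}\phi_0,\phi_0\big\rangle\,d\mu(\pi).$$
By Corollary 2.3(2), the double integral of the absolute value is at most $\int|c(\pi)|\,\|\pi(f^\vee)\|_1\,d\mu(\pi)$, which is finite. Hence $J$ is integrable, and
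$$\int_PJ(x)\,d_rx=\int c(\pi)\,\mathrm{tr}\,\pi(f^\vee)\,d\mu(\pi)=\int_{\mathcal A}\theta(a)\int c(\pi)\,\Theta_\pi\big(C(a)^{-1}\big)\,d\mu(\pi)\,d^*a.\tag{4.2}$$

**Step 2: the geometric side.** Put
$$\theta_j(h)=\begin{cases}\theta(a(h))\,|\delta(h)|^{-1}&\text{if }|\delta(h)|=q^{-j},\\0&\text{otherwise.}\end{cases}$$
By (3.1), $f(x^{-1}hx)$ vanishes unless $h\in G^{\mathrm{cyc}}$ and $x\in\mathbf x(h)^{-1}P_0$. By (2.1), this coset has volume $|\delta(h)|^{-1}\mathrm{vol}(P_0)$. Therefore
$$\int_{|\det x|=q^j}f(x^{-1}hx)\,d_rx=\theta_j(h).$$
The function $\theta_j$ is bounded, and the same computation applies to $|f|$. So Fubini's theorem and (2.3) give
$$J_j:=\int_{|\det x|=q^j}J(x)\,d_rx=\iint m_1(p_1)m_2(p_2)\,\theta_j(p_1gp_2)\,d_rp_1\,d_rp_2.$$

Substitute $p=p_2p_1$. Then $d_rp_1=q^{-i}d_rp$, and (3.1) gives $\theta_j(p_1gp_2)=q^{-i}\theta_{i+j}(pg)$. By Corollary 2.3(1),
$$\int_Pm_1(p_2^{-1}p)m_2(p_2)\,d_rp_2=\Big\langle\tau(p)^{-1}\int_Pm_2(p_2)\tau(p_2)\phi_0\,d_rp_2,\ \phi'\Big\rangle=\langle\tau(p)^{-1}\phi,\phi'\rangle.$$
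Since $q^{-2i}\phi=\nu^2\phi$, it follows from (2.1) that
$$J_j=\int_P|\det p|^{-1}\big\langle\tau(p)^{-1}\nu\phi,\nu\phi'\big\rangle\,\theta_{i+j}(pg)\,d_rp.$$

Now write $pg=x^{-1}C(a)x$ with $x\in X_g$. Then $p^{-1}=gx^{-1}C(a)^{-1}x$ and $|\det p|^{-1}=|\det g|/|a_n|$. Formula (3.2) yields
$$J_j=\int_{\mathcal A}\theta(a)K_{i+j}(a)\,d^*a.$$

Since $J$ is integrable, the series $\sum_jJ_j$ converges absolutely to (4.2). This proves the identity of distributions. Local constancy follows from §4.1. ∎

## 5. Proof of the main theorems

### 5.1. Known properties of the correspondence

We use the following results of [DKV, Ta]. For positive characteristic, see [Ba1, Ba2, Ba3].

**(JL1)** The map $\mathrm{JL}$ identifies $\mathrm{Temp}(G')$ with a union of components of $\mathrm{Temp}(G)$. It preserves central characters and commutes with twisting. For tempered $\rho$, the representation $\mathrm{JL}(\rho)$ has the same cuspidal support as $\pi_\rho$. Both are generic, so they are isomorphic.

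**(JL2)** Suppose that $\gamma\in G'$ and $h\in G$ have the same separable characteristic polynomial. Then $\Theta_{\mathrm{JL}(\rho)}(h)=\epsilon\,\Theta_\rho(\gamma)$. If $\pi$ is tempered and is not in the image of $\mathrm{JL}$, then $\Theta_\pi(h)=0$.

**(JL3)** For each $f'\in C_c^\infty(G')$ there is $f\in C_c^\infty(G)$ such that the measures $f'\,d\gamma$ and $f\,dh$ have the same image on $\mathcal A$.

The last statement is the transfer of orbital integrals, rewritten by the Weyl integration formula.

### 5.2. Plancherel measures

The transfer of Plancherel measures is known; see [AP]. We include a proof that fixes the normalization and applies in every characteristic. It uses the Fourier transform of Godement and Jacquet [GJ].

**Lemma 5.1.** *With the Haar measures of §1.2, we have $\mu'=\mathrm{JL}^*\mu$.*

*Proof.* Put $\kappa(\gamma)=\psi(\mathrm{Trd}\,\gamma)\,|\mathrm{Nrd}\,\gamma|^{n/2}$, and define
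$$Uf'(\xi)=\int_{G'}f'(\xi\gamma)\kappa(\gamma)\,d\gamma.$$
Multiplication by $|\mathrm{Nrd}|^{-n/2}$ identifies $L^2(G')$ with $L^2(B)$. Under this identification, $f'\mapsto(Uf')^\vee$ is the Fourier transform. Hence $U$ is unitary. It commutes with left and right translations, so it acts in the Plancherel decomposition by scalars $u'(\rho)$ of absolute value one. Evaluating at $\xi=1$ gives
$$\int_{G'}f'\kappa\,d\gamma=\int u'(\rho)\,\mathrm{tr}\,\rho(f'^\vee)\,d\mu'(\rho).$$
The same holds on $G$, with scalars $u(\pi)$ of absolute value one.

Choose $f$ as in (JL3). The function $\kappa$ depends only on the characteristic polynomial, so $\int f'\kappa=\int f\kappa$. By (JL2), the two measures
$$u'\,d\mu'\qquad\text{and}\qquad\epsilon\,(u\circ\mathrm{JL})\,d(\mathrm{JL}^*\mu)$$
give the same integral to every function $\rho\mapsto\mathrm{tr}\,\rho(f'^\vee)$.

By the trace Paley–Wiener theorem [BDK], these functions include all regular functions on any one tempered component, extended by zero. By the Stone–Weierstrass theorem, such functions are dense among the continuous functions on that component. So the two measures agree. Taking total variations proves the lemma. ∎

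### 5.3. Completion of the proofs

*Proof of Theorem 1.4.* Let $\gamma\in G'$ be regular semisimple. Proposition 4.1, (JL1), (JL2) and Lemma 5.1 give
$$\epsilon K(\gamma)=\int_{\mathrm{Temp}(G')}c(\pi_\rho)\,\Theta_\rho(\gamma^{-1})\,d\mu'(\rho).$$
By §4.1, this function is locally integrable. For $f\in C_c^\infty(G')$ it satisfies
$$\epsilon\int_{G'}K(\gamma)f(\gamma)\,d\gamma=\int c(\pi_\rho)\,\mathrm{tr}\,\rho(f^\vee)\,d\mu'(\rho).\tag{5.1}$$

For every irreducible smooth $\rho$, Proposition 2.4 gives
$$c(\pi_\rho)=\mathrm{tr}\,I(\rho)(\Phi).$$
The right side is a regular function of the cuspidal support of $\rho$, and it vanishes outside finitely many Bernstein components. By Bernstein's theorem [Be2], there is an element $\mathfrak z$ of the center that acts on each $\rho$ by $c(\pi_\rho)$. By the Plancherel formula, the value of the distribution $\mathfrak z$ on $f$ is the right side of (5.1). Hence $\mathfrak z=\epsilon K$. ∎

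*Proof of Theorem 1.5.* The map $f\mapsto(\rho(f^\vee))_\rho$ gives
$$L^2(G')\cong\int^\oplus\rho\otimes\rho^\vee\,d\mu'(\rho),$$
with $R$ acting on the first factor. Each $\mathrm{JL}(\rho)$ acts on $\mathcal H$. This family is measurable, since its matrix coefficients on $\mathcal S$ are continuous in $\rho$. Define $\omega$ as the direct integral of the representations $\mathrm{JL}(\rho)\otimes\rho\otimes\rho^\vee$.

The formula on $ZP$ holds because $\mathrm{JL}(\rho)$ extends $\tau$ and has the central character of $\rho$. For $g\notin ZP$, the left side of (1.2) is
$$\int c(\pi_\rho)\,\big\langle\rho(f^\vee),\rho(f'^\vee)\big\rangle_{\mathrm{HS}}\,d\mu'(\rho)=\langle R(\mathfrak z)f,f'\rangle.$$
Since $\mathfrak z=\epsilon K$, this is the right side of (1.2). Uniqueness follows from the density of $\mathcal S\otimes C_c^\infty(G')$. ∎

*Proof of Theorem 1.2 and Corollary 1.3.* For $G'=D^\times$, every irreducible $\rho$ is cuspidal, so $\pi_\rho=\mathrm{JL}(\rho)$. The element $\mathfrak z$ is supported on finitely many components. Some compact open normal subgroup $V\subset D^\times$ acts trivially on all representations in these components. Hence $\mathfrak z$ equals its convolution with the idempotent of $V$, and so lies in $C_c^\infty(D^\times)$. Taking the trace of
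$$(-1)^{n-1}\int_{D^\times}K(\gamma)\rho(\gamma)\,d\gamma=c(\mathrm{JL}(\rho))\cdot\mathrm{id}$$
proves Theorem 1.2.

For the corollary, apply Corollary 2.3(2) to $A=\pi(f)$. This gives
$$\mathrm{tr}\,\pi(f)=\int_P\int_Gf(x^{-1}gx)\,\langle\pi(g)\phi_0,\phi_0\rangle\,dg\,d_rx.$$
The set $ZP$ has measure zero, so we may insert Theorem 1.2. ∎

## 6. The case of $\mathrm{GL}_2(F)$

We check that Theorem 1.5 specializes to the classical construction, including its sign and its measure. Let $B$ be a quaternion algebra. Then $\epsilon=1$ if $B$ is split, and $\epsilon=-1$ otherwise. We identify $\mathcal S\otimes C_c^\infty(B^\times)$ with $C_c^\infty(F^\times\times B^\times)$.

Take $w=\begin{pmatrix}0&1\\-1&0\end{pmatrix}$. The set $X_w$ is the single point $x=\mathrm{diag}(-1,1)$, and
$$wx^{-1}C(a(\gamma))^{-1}x=\begin{pmatrix}\mathrm{Nrd}\,\gamma^{-1}&\mathrm{Trd}\,\gamma^{-1}\\0&1\end{pmatrix}.$$
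Thus (1.2) reads
$$\omega(w)\Psi(y,\xi)=\epsilon\int_{B^\times}\frac{|y|^2}{|\mathrm{Nrd}\,\gamma|}\,\psi\big(y\,\mathrm{Trd}\,\gamma^{-1}\big)\,\Psi\Big(\frac{y}{\mathrm{Nrd}\,\gamma},\ \xi\gamma\Big)\,d\gamma.$$

Write $\Psi(y,\xi)=|y|\,\varphi(\eta,u)$, where $\eta=\xi^{-1}$ and $u=y\,\mathrm{Nrd}\,\xi$. Substituting $\eta'=\gamma^{-1}\eta$, we obtain
$$\omega(w)\varphi(\eta,u)=\epsilon\,|u|^2\int_B\psi\big(u\,\mathrm{Trd}(\eta'\bar\eta)\big)\,\varphi(\eta',u)\,d^+\eta'.$$
In the same coordinates,
$$\omega\begin{pmatrix}1&b\\0&1\end{pmatrix}\varphi(\eta,u)=\psi(bu\,\mathrm{Nrd}\,\eta)\,\varphi(\eta,u).$$
For each $u\in F^\times$, these are the formulas for the Weil representation of the quadratic space $(B,u\,\mathrm{Nrd})$ in [JL, §1].

## References

[AP] A.-M. Aubert and R. Plymen, *Plancherel measure for GL(n,F) and GL(m,D): explicit formulas and Bernstein decomposition*, J. Number Theory 112 (2005).

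[Ba1] A. I. Badulescu, *Correspondance de Jacquet–Langlands pour les corps locaux de caractéristique non nulle*, Ann. Sci. École Norm. Sup. 35 (2002).

[Ba2] A. I. Badulescu, *Un résultat de transfert et un résultat d'intégrabilité locale des caractères en caractéristique non nulle*, J. Reine Angew. Math. 565 (2003).

[Ba3] A. I. Badulescu, *Un résultat d'irréductibilité en caractéristique non nulle*, Tohoku Math. J. 56 (2004).

[Be1] J. Bernstein, *P-invariant distributions on GL(N) and the classification of unitary representations of GL(N) (non-Archimedean case)*, Lecture Notes in Math. 1041, 1984.

[Be2] J. Bernstein, *Le « centre » de Bernstein*, in Représentations des groupes réductifs sur un corps local, Hermann, 1984.

[BDK] J. Bernstein, P. Deligne and D. Kazhdan, *Trace Paley–Wiener theorem for reductive p-adic groups*, J. Analyse Math. 47 (1986).

[BH] C. Bushnell and G. Henniart, *Explicit local Jacquet–Langlands correspondence: the non-dyadic wild case*, arXiv:1709.09609.

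[BP] R. Beuzart-Plessis, *Plancherel formula for $\mathrm{GL}_n(F)\backslash\mathrm{GL}_n(E)$ and applications to the Ichino–Ikeda and formal degree conjectures for unitary groups*, arXiv:1812.00047.

[BZ] J. Bernstein and A. Zelevinsky, *Induced representations of reductive p-adic groups I*, Ann. Sci. École Norm. Sup. 10 (1977).

[Ch] J. Chai, *A weak kernel formula for Bessel functions*, arXiv:1512.02365.

[CN] S. Cheng and B. C. Ngô, *On a conjecture of Braverman and Kazhdan*, Int. Math. Res. Not. (2018).

[DKV] P. Deligne, D. Kazhdan and M.-F. Vignéras, *Représentations des algèbres centrales simples p-adiques*, in Représentations des groupes réductifs sur un corps local, Hermann, 1984.

[DM] M. Duflo and C. C. Moore, *On the regular representation of a nonunimodular locally compact group*, J. Funct. Anal. 21 (1976).

[GJ] R. Godement and H. Jacquet, *Zeta functions of simple algebras*, Lecture Notes in Math. 260, 1972.

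[GK] I. M. Gelfand and D. Kazhdan, *Representations of the group GL(n,K) where K is a local field*, in Lie groups and their representations, 1975.

[HT] M. Harris and R. Taylor, *The geometry and cohomology of some simple Shimura varieties*, Ann. of Math. Studies 151, 2001.

[JL] H. Jacquet and R. P. Langlands, *Automorphic forms on GL(2)*, Lecture Notes in Math. 114, 1970.

[JZ] H. Jacquet and D. Zagier, *Eisenstein series and the Selberg trace formula II*, Trans. Amer. Math. Soc. 300 (1987).

[Ka] D. Kazhdan, *"Forms" of the principal series for $\mathrm{GL}_n$*, in Functional analysis on the eve of the 21st century, Vol. 1, Birkhäuser, 1995.

[Le] B. Lemaire, *Intégrabilité locale des caractères-distributions de $\mathrm{GL}_N(F)$ où $F$ est un corps local non-archimédien de caractéristique quelconque*, Compositio Math. 100 (1996).

[Mi] Y. Mieda, *Geometric approach to the local Jacquet–Langlands correspondence*, arXiv:1112.6116.

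[Ro] J. Rogawski, *Representations of GL(n) and division algebras over a p-adic field*, Duke Math. J. 50 (1983).

[Sa] Y. Sakellaridis, *Transfer operators and Hankel transforms between relative trace formulas, I and II*, arXiv:1804.02383 and arXiv:1805.04640.

[SS] V. Sécherre and S. Stevens, *Towards an explicit local Jacquet–Langlands correspondence beyond the cuspidal case*, Compositio Math. 155 (2019).

[Ta] M. Tadić, *Induced representations of GL(n,A) for p-adic division algebras A*, J. Reine Angew. Math. 405 (1990).

[vD] G. van Dijk, *Computation of certain induced characters of p-adic groups*, Math. Ann. 199 (1972).

[Wa] J.-L. Waldspurger, *La formule de Plancherel pour les groupes p-adiques, d'après Harish-Chandra*, J. Inst. Math. Jussieu 2 (2003).

[We] J. Weinstein, *The local Jacquet–Langlands correspondence via Fourier analysis*, J. Théor. Nombres Bordeaux 22 (2010).
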